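\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{definition-lemma}[equation]{Definition-Lemma}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
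\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\mm}{\mathbf m}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{Log Calabi--Yau varieties and integral points over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Campana's conjecture, in the function field form given by Javanpeykar and Rousseau, predicts that a variety of log Kodaira dimension zero is geometrically special: one fixed pointed curve admits pointed maps to it whose graphs are Zariski dense. We prove this in every dimension for the complement of a log canonical anticanonical divisor in a Fano manifold. More generally, we prove it for any affine complement of such a divisor in a rationally connected manifold, and for all smooth affine surfaces of log Kodaira dimension zero. For non-constant pairs over $\bC(t)$ with split maximal boundary, we prove that integral points are Zariski dense. Both results survive the removal of a closed subset of codimension two. The maps are obtained by gluing multiple covers of algebraic cylinders to a rational curve whose punctures can be placed at will.
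\end{abstract}

\maketitle

\section{Introduction and statements of main results}

Varieties of log Kodaira dimension zero are expected to have many integral points, over number fields and over function fields. For a complex variety $U$ and the function field of a curve, the constant points are already dense, so the right question is about maps that all pass through one point. Following \cite{JR}, we call $U$ \emph{geometrically special} if every dense open subset contains a point $u$ with the following property: there are a smooth connected affine curve $C$, a point $c\in C$, and morphisms $f_1,f_2,\dots\colon C\to U$ with $f_i(c)=u$, whose graphs have Zariski dense union in $C\times U$. Campana's conjecture \cite{Ca04,Ca11,JR} says that the special varieties are exactly the geometrically special ones. A basic case is:

\begin{conjecture}\label{conj:main}
A smooth complex variety with $\bar\kappa(U)=0$ is geometrically special.
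\end{conjecture}

Such a variety is not covered by affine lines. So the curves have to be found one by one, in unbounded degree, and yet all with the same domain and the same punctures. We do this in the following setting.

\begin{assumption}\label{ass:main}
Let $U$ be a smooth connected affine complex variety of dimension $n\ge1$ with $\bar\kappa(U)\geq 0$. We assume that some projective snc compactification $(Y,E)$ of $U$ contains a very free rational curve $C$ with $(K_Y+E)\cdot C\le 0$. We put $d=E\cdot C$.
\end{assumption}

These are the cases we have in mind.

\begin{example}[Anticanonical complements]\label{ex:anti}
Let $X$ be smooth, projective and rationally connected, and let $D\in|-K_X|$ with $(X,D)$ log canonical. Suppose $U=X\setminus D$ is affine, which is automatic if $X$ is Fano. Take a log resolution $Y\to X$ that is an isomorphism away from $\Sing D$, and let $E=Y\setminus U$. Log canonicity gives $\bar\kappa(U)=0$. A general very free curve on $X$ misses $\Sing D$, so it lifts to $Y$ with $(K_Y+E)\cdot C=0$. The same reasoning applies to normal $X$, provided that $U$ is smooth and the smooth locus of $X$ contains a very free curve.
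\end{example}

\begin{example}[Hypersurfaces]\label{ex:hyp}
Take $X=\bP^n$ and $D$ a log canonical hypersurface of degree $n+1$, for instance a smooth quartic surface in $\bP^3$. Then $C$ can be a line, and $d=n+1$.
\end{example}

\begin{example}[Surfaces]\label{ex:surf}
Let $U$ be any smooth affine surface with $\bar\kappa(U)=0$. Its boundary $E$ is the support of an effective ample divisor $A$. The log minimal model program and abundance for surfaces give a birational morphism $Y\to X$ to a dlt pair $(X,D)$ with $K_X+D\sim_\bQ0$. The image $A_X$ of $A$ is ample, so $(X,D-\epsilon A_X)$ is a klt log Fano pair. Hence the anticanonical model $X'$ of $X$ is a log del Pezzo surface. Its smooth locus is rationally connected by \cite{KMc}. A general very free curve in that locus misses the finite set over which $Y\to X'$ is not an isomorphism, and its lift satisfies $(K_Y+E)\cdot C=0$.
\end{example}

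\begin{theorem}\label{thm:special}
Let $U$ be as in Assumption~\ref{ass:main}, let $Z\subset U$ be closed of codimension at least two, and put $N=d+2n$. For very general $(S,u)\in\bC^N\times U$ there are countably many morphisms
\[
f\colon \bP^1\setminus S\to U\setminus Z,\qquad f(\infty)=u,
\]
whose graphs have Zariski dense union in $\bP^1\times U$. In particular $U$ and $U\setminus Z$ are geometrically special, and Conjecture~\ref{conj:main} holds in Examples~\ref{ex:anti}--\ref{ex:surf}.
\end{theorem}

In Example~\ref{ex:hyp}, $3n+1$ punctures suffice. By adding general hyperplanes, the complement of every log canonical hypersurface of degree at most $n+1$ in $\bP^n$ is geometrically special. The assertion about $Z$ confirms, for these varieties, the expectation that density is insensitive to subsets of codimension two; see \cite{HT01,BJL}.

\subsection{Application to integral points}
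The method also applies to pairs that vary. Let $F=\bC(t)$. Let $X$ be a smooth projective $F$-variety of dimension $n\geq 1$, let $D\in|-K_X|$, and let $\Omega$ be an $n$-form with divisor $-D$. We say that $(X,D)$ has \emph{split maximal boundary} if on some smooth projective birational model there is an $F$-point $q$, with local parameters $z_1,\dots,z_n$, such that
\begin{equation}\label{eq:split}
\Omega=h\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n},\qquad h\text{ a unit at }q.
\end{equation}

\begin{theorem}\label{thm:integral}
Let $X$ be smooth, projective and geometrically rationally connected over $F=\bC(t)$. Let $D\in|-K_X|$ be such that $(X,D)$ is log canonical with split maximal boundary and $U=X\setminus D$ is affine. Let $Z\subset U$ be closed of codimension at least two, and let $\cV\to\bP^1$ be any separated model of finite type of $U\setminus Z$. Then there is a finite set $S\subset\bP^1$ such that $\cV(\bP^1\setminus S)$ is Zariski dense in $U$.
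\end{theorem}

No field extension is needed, and $U$ need not be rational. For example, let $X$ be a smooth cubic threefold over $F$ with a plane section that is a triangle of $F$-lines. Let $D$ be the sum of two general hyperplane sections through that plane. At a vertex of the triangle, $D$ has equation $x(ab+xg)=0$ for local parameters $a,b,x$ and a regular function $g$. The substitution $x=abz$ gives \eqref{eq:split}.

\begin{remark}
We do not prove Conjecture~\ref{conj:main} in general. Affineness is used in an essential way, and the argument says nothing about compact Calabi--Yau manifolds or about number fields. Remark~\ref{rem:sharp} explains why Theorem~\ref{thm:integral} has a hypothesis on the boundary.
\end{remark}

\subsection{Geometric motivation for the construction}
For $U=\bG_m^n$ the maps can be written down. Fix $2n$ punctures $b_i$ and $b_i+\delta_i$, and set
\[
f_\mm(t)=\Bigl(u_i\bigl(1-\tfrac{\delta_i}{t-b_i}\bigr)^{m_i}\Bigr)_{1\le i\le n},\qquad \mm\in\bZ_{>0}^n .
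\]
This formula uses the group law, which a general $U$ lacks. But its limit as $\delta\to0$ makes sense without one. The limit is a comb, whose handle is constant and whose teeth are multiple covers of $n$ copies of $\bG_m$.

We build such combs in $U$ and smooth them. The pullback of the log tangent bundle is trivial, so the smoothing exists for any general position of the punctures, and one very general position works for all $\mm$. Density can then be read off from the first order term in $\delta$, provided the teeth point in independent directions.

We do not show that there are $n$ independent copies of $\bG_m$ through one point. Instead we take a very free curve as the handle, attach the teeth near different punctures, and compare their directions using the trivialization along the handle. Very freeness says exactly that the normal directions at the punctures span. So what we need is a copy of $\bG_m$ meeting a given boundary divisor transversally. We obtain it by keeping one puncture fixed and letting all the others collide. The main point is that the contact with the boundary at the fixed puncture survives in the limit; see Proposition~\ref{prop:cylinder}.

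\bigskip\noindent\textbf{Related works.}
Geometric specialness was proved for proper rationally connected varieties and abelian varieties in \cite{JR}, for algebraic groups and elliptic K3 surfaces in \cite{Ba}, and for certain symmetric products in \cite{BJL}. Hassett and Tschinkel \cite{HT08} proved density of integral points over function fields for log Fano pairs whose boundary has positive normal bundle; see also \cite{CZ}. Those arguments use covering families of affine lines. Over number fields, potential density for complements of smooth anticanonical curves in del Pezzo surfaces is proved in \cite{HT01}.

The deformation theory of curves with prescribed contact that we use is from \cite[\S5]{KMc}. Two further ideas come from the curve counts of Keel--Yu \cite{KY} and Keel--White--Yu \cite{KWY}. One is to study the map recording the pointed domain and the image of one point, which is \'etale where the log tangent bundle pulls back to a trivial bundle. The other is to rule out bubbling at a general point by the absence of affine lines. Lemma~\ref{lem:disk} is a non-archimedean form of Brody's reparametrization, and the smoothing of combs goes back to \cite{KMM}.

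\section{Basic moduli spaces}\label{sec:moduli}

We treat constant and non-constant pairs together.

\begin{notation}\label{not:family}
Let $B=\bP^1$. Let $\pi\colon\cY\to B$ be a morphism from a smooth projective complex variety, with geometrically connected generic fibre $Y$ of dimension $n\ge 1$. Let $E\subset Y$ be an snc divisor such that $Y\setminus E$ is affine with $\bar\kappa\ge0$. Write $\cE=\sum\cE_l$ for the closure of $E$, and put $\cU=\cY\setminus\cE$.

Choose a dense open subset $B^\circ\subset B$ over which the following hold: $\pi$ is smooth, $\cE$ is relatively snc, $\cU\to B^\circ$ is affine, and a fixed positive multiple of $K_{\cY_b}+\cE_b$ is effective on each fibre. For a product family we take $B^\circ=B$. Fix $c\in B^\circ$ and a coordinate $t$ on $B$ with $c=\infty$.

Let $\cY^\circ$ be the union of $\pi^{-1}(B^\circ)$ and the part of $\cU$ where $\pi$ is smooth. On $\cY^\circ$ we have the rank $n$ vector bundle $\cT=T_{\cY/B}(-\log\cE)$.
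\end{notation}

The \emph{poles} of a map $f$ from a curve to $\cY$ are the points of $f^{-1}(\cE)$. A pole is \emph{simple} if it has multiplicity one in $f^*\cE$. A map to $\cY^\circ$ is \emph{log trivial} if $f^*\cT$ is a trivial bundle. For a section $\sigma$ of $\pi$ put
\[
e(\sigma)=\deg\sigma^*(K_{\cY/B}+\cE).
\]
Every section lies in the smooth locus of $\pi$. So a section whose poles are in $B^\circ$ maps into $\cY^\circ$, and $\deg\sigma^*\cT=-e(\sigma)$.

A section is \emph{free} (resp.\ \emph{very free}) if its normal bundle is nef (resp.\ ample). Free sections form a smooth scheme, and the evaluation map from the universal section to $\cY$ is smooth. Hence a general deformation of a free section misses any given closed subset of codimension at least two, and is transverse to any given reduced divisor; see \cite[II.3]{Ko}.

\begin{definition-lemma}\label{def:moduli}
Let $T$ be a smooth variety, $\cC\to T$ a flat projective family of connected nodal curves of genus zero, and $\rho\colon\cC\to B$ a morphism. Let $q_0,\dots,q_N$ be disjoint sections in the smooth locus of $\cC\to T$, which $\rho$ maps into $B^\circ$. Fix integers $\mu_{al}\ge0$ for $1\le a\le N$. Let $M$ be the $T$-scheme of maps $f\colon\cC_\tau\to\cY^\circ$ with
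\[
\pi\circ f=\rho,\qquad f^*\cE_l=\sum_{a=1}^N\mu_{al}\,q_a\quad\text{for all }l,
\]
the second equality being one of closed subschemes. Let
\[
\Phi\colon M\to T\times_B\cU,\qquad f\mapsto(\tau,f(q_0)).
\]
The log trivial maps form an open subscheme $M^{\tr}\subset M$, and $\Phi$ is \'etale on $M^{\tr}$. The tangent space to the fibre of $M\to T$ at $f$ is $H^0(f^*\cT)$.
\end{definition-lemma}

\begin{proof}
Take relative local coordinates $z_1,\dots,z_n$ with $\cE=\{z_1\cdots z_r=0\}$. The condition on $f$ says that for $l\le r$, the function $f^*z_l$ is a unit times a prescribed non-zero-divisor. So along a small extension of the base, with ideal $I$, the map $f$ lifts locally, and the lifts form a torsor under $f^*\cT\otimes I$. This gives the tangent space. The lifts with prescribed value at $q_0$ form a torsor under $f^*\cT(-q_0)\otimes I$. If $f^*\cT$ is trivial, this sheaf has no cohomology, so $\Phi$ is \'etale at $f$. In that case also $H^1(f^*\cT)=0$, so a frame extends to nearby fibres. This gives openness.
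\end{proof}

By an \emph{affine line} in a variety we mean a non-constant morphism from $\bA^1$. The next fact is standard; see \cite[\S5]{KMc}.

\begin{lemma}\label{lem:nolines}
Let $b\in B^\circ$. A very general point of $\cU_b$ lies on no affine line in $\cU_b$. The same holds for the generic point of $\cU_b$, over the algebraic closure of $\bC(\cU_b)$.
\end{lemma}

\begin{proof}
If either assertion fails, there is a family of non-constant maps $g_\tau\colon\bP^1\to\cY_b$, over a smooth base, with no poles other than $\infty$ and with $\tau\mapsto g_\tau(0)$ dominant. After shrinking the base, the contact orders are constant. For general $\tau$, the derivatives in $\tau$ are sections of $g_\tau^*\cT$ that generate the fibre at $0$. So $g_\tau^*\cT$ is nef. Its degree is at most zero, because a multiple of $K_{\cY_b}+\cE_b$ is effective and $g_\tau(0)$ is general. Thus it is trivial. But $dg_\tau$ is a non-zero map to it from $T_{\bP^1}(-\log\infty)=\cO(1)$, a contradiction.
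\end{proof}

\section{Bounding disks}\label{sec:disks}

Affineness enters through the following lemma.

\begin{lemma}\label{lem:disk}
Let $k$ be an algebraically closed field and $R=k[[s]]$. Let $V$ be an affine $k$-variety, and $u\in V(k)$ a point lying on no affine line. Let
\[
\gamma\colon k[V]\to R[[\xi]][1/s]
\]
be a $k$-algebra homomorphism with $\gamma(g)|_{\xi=0}=g(u)$ for all $g$. Then the image of $\gamma$ lies in $R[[\xi]]$.
\end{lemma}

\begin{proof}
Choose generators $g_1,\dots,g_r$ of $k[V]$, and write $\gamma(g_l)=\sum_j a_{lj}\xi^j$. The $s$-adic valuations of the $a_{lj}$ are bounded below. Suppose one of them is negative. Then
\[
\alpha=\max_{l,\ j\ge1}\frac{-\val(a_{lj})}{j}
\]
exists and is a positive rational number. Substitute $\xi=s^\alpha\zeta$. The coefficients of the resulting series in $\zeta$ have non-negative valuations tending to infinity. At least one coefficient with $j\ge1$ has valuation zero. Reducing modulo the elements of positive valuation gives a homomorphism $k[V]\to k[\zeta]$. It defines an affine line through $u$, a contradiction.
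\end{proof}

\begin{lemma}\label{lem:rigid}
Let $u\in\cU_c$ lie on no affine line in $\cU_c$, and let $S\subset B\setminus\{c\}$ be finite. A family of sections through $u$ with poles in $S$, parametrized by a smooth connected affine curve $T$, is constant.
\end{lemma}

\begin{proof}
Choose an open neighborhood $B'\subset B^\circ\setminus S$ of $c$ that omits at least two points of $B$. Then $V=\cU\cap\pi^{-1}(B')$ is affine. Its affine lines lie in fibres, so none passes through $u$.

The family gives a homomorphism $\bC[V]\to\bC[T]\otimes\bC[B']$. Expand in a local coordinate $\xi$ at $c$. The Taylor coefficients are regular functions on $T$. A point at infinity of $T$ gives an embedding $\bC[T]\subset\bC((s))$, and Lemma~\ref{lem:disk} shows that the coefficients are regular at that point too. So they are constant.
\end{proof}

\begin{proposition}\label{prop:trivial}
Let $\sigma$ be a free section with $e(\sigma)\le0$, and put $d=\cE\cdot\sigma$. A general deformation of $\sigma$ has $d$ simple poles, all in $B^\circ\setminus\{c\}$, and is log trivial.
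\end{proposition}

\begin{proof}
Since $\cE$ meets each fibre in codimension two in $\cY$, the statement about the poles holds on a non-empty smooth irreducible open family $H$ of free deformations of $\sigma$. Consider
\[
\Psi\colon H\to\Sym^dB\times\cU_c,\qquad f\mapsto(f^*\cE,f(c)).
\]
Evaluation at $c$ is dominant. So by Lemmas~\ref{lem:nolines} and~\ref{lem:rigid}, the fibre of $\Psi$ through a very general point of $H$ is finite. As we are in characteristic zero, $d\Psi$ is injective at a general $f\in H$.

The kernel of $d\Psi$ contains $H^0(f^*\cT(-c))$, so this space vanishes. Hence every summand of $f^*\cT$ has degree at most zero. The total degree is $-e(\sigma)\ge0$, so $f^*\cT$ is trivial.
\end{proof}

\section{Cylinders}\label{sec:cylinders}

\begin{definition}
A \emph{cylinder} is a non-constant map $g\colon\bP^1\to\cY_b$, for some $b\in B^\circ$, whose poles lie in $\{0,\infty\}$.

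A component $\cE_l$ of $\cE$ is \emph{accessible} if for some $b\in B^\circ$ there is a free rational curve $C$ in $\cY_b$ with $(K_{\cY_b}+\cE_b)\cdot C\le0$ and $\cE_l\cdot C>0$.
\end{definition}

\subsection{Colliding all poles but one}

\begin{proposition}\label{prop:cylinder}
If $\cE_l$ is accessible, there is a log trivial cylinder $g$ with a simple pole at $0$ and $g(0)\in\cE_l$.
\end{proposition}

\begin{proof}
We work in the fibre containing $C$. In this proof we write it as $(Y,E)$, with $U=Y\setminus E$ and $\cT=T_Y(-\log E)$.

Apply Proposition~\ref{prop:trivial} to the graph of $C$ in the product family. We obtain a log trivial map $\bP^1\to Y$ with simple poles, one of which maps to an irreducible component $E_1$ of $\cE_l\cap Y$. Choose a coordinate $y$ on $\bP^1$ such that this pole is $0$ and $\infty$ is not a pole. Write the other poles as $1+a_2,\dots,1+a_d$.

\emph{The degeneration.} We keep the first pole at $0$ and move the others along the line $y_i=1+a_is$. By Definition-Lemma~\ref{def:moduli}, with $q_0=\infty$, the log trivial maps with such poles and the given contact data form a scheme \'etale over $\bA^1_s\times U$. It is non-empty, since it has a point with $s=1$. The function field of one of its components is finite over $\bC(U)(s)$. So it embeds in a field of Puiseux series over $k=\overline{\bC(U)}$.

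Replace $s$ by a suitable root, and put $R=k[[s]]$ and $K=k((s))$. We get a log trivial map
\[
f\colon\bP^1_K\to Y,\qquad f(\infty)=u,
\]
where $u\in U(k)$ is the generic point. Its poles are simple. They are $0$, which maps to $E_1$, and points $y_2,\dots,y_d\in1+s\bC[s]$.

Put $\xi=1/y$. For $g\in k[U]$ we can write
\[
f^*g=\frac{Q(\xi)}{\prod_{i\ge2}(1-y_i\xi)^j},\qquad Q\in K[\xi].
\]
By Lemmas~\ref{lem:nolines} and~\ref{lem:disk}, $f^*g\in R[[\xi]]$, and so $Q\in R[\xi]$. Thus $f$ extends to a morphism
\[
P=\bP^1_R\setminus\{0,y_2,\dots,y_d\}\longrightarrow U .
\]
Its special fibre extends to a map $\bar f\colon\bP^1_k\to Y$ with $\bar f(\infty)=u$ and with poles in $\{0,1\}$. We have to determine its behavior at $0$.

\emph{A differential equation.} Let $\partial_1,\dots,\partial_n$ be a basis of the $\bC$-derivations of $k$, acting on $K$ coefficientwise. Let these derivations and $\partial_s$ act on $K(y)$, killing $y$. Each such derivation $\partial$ gives a section $\partial f$ of $f^*T_Y$, defined by $dg(\partial f)=\partial(f^*g)$.

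Near a pole $p$, a local equation of $E$ pulls back to $y-p$ times a unit. So $\partial f$ is a regular section of $f^*\cT$ at $p$ whenever $\partial p=0$. Hence $\partial_1f,\dots,\partial_nf$ are global sections of the trivial bundle $f^*\cT$. They form a basis at $\infty$, since $u$ is the generic point, and so they form a frame everywhere. The section $\partial_sf$ of $f^*\cT$ is regular away from $y_2,\dots,y_d$. Therefore
\begin{equation}\label{eq:ode}
\partial_sf=\sum_{j=1}^n\beta_j\,\partial_jf,
\end{equation}
where the functions $\beta_j\in K(y)$ have no poles other than $y_2,\dots,y_d$.

Our derivations preserve the coordinate ring of $P$. So $\partial_sf$ and the $\partial_jf$ are sections of $f^*T_U$ over $P$. The $\partial_jf$ form a frame near the point $\infty$ of the special fibre. Hence the $\beta_j$ have no pole along the special fibre of $\bP^1_R$. Their polar divisors on this regular scheme are thus supported on the sections $y_2,\dots,y_d$, which miss the point $s=y=0$. We conclude that $\beta_j\in k[[s,y]]$.

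\emph{The pole at $0$.} Let $0\ne g\in\bC[U]$. Expand $G=f^*g\in k[[s,y]][1/y]$ as $\sum_{i\geq 0} G_is^i$ with $G_i\in k((y))$, so that $G_0=\bar f^*g$. By \eqref{eq:ode}, $\partial_sG=\sum_j\beta_j\partial_jG$. This expresses $(i+1)G_{i+1}$ as a $k[[y]]$-linear combination of the $\partial_jG_0,\dots,\partial_jG_i$. The $\partial_j$ do not lower the order in $y$. By induction, $\ord_yG_i\ge\ord_yG_0$ for every $i$. That is,
\[
\ord_0\bar f^*g=\ord_0f^*g .
\]
The vectors $\partial_jf(0)$ span the tangent space of $E_1$, so $f(0)$ is the generic point of $E_1$. As the pole is simple, the right hand side equals $\ord_{E_1}g$. So the valuation $g\mapsto\ord_0\bar f^*g$ of $\bC(U)$ is $\ord_{E_1}$. This means that $\bar f$ has a simple pole at $0$, which maps to the generic point of $E_1$.

Finally, the $\partial_j\bar f$ are global sections of $\bar f^*\cT$ that generate the fibre at $\infty$. The degree of this bundle is at most zero, as in Lemma~\ref{lem:nolines}, so it is trivial. Spread $\bar f$ out over a finitely generated $\bC$-subalgebra of $k$, specialize at a general point, and move $1$ to $\infty$ by an automorphism of $\bP^1$ fixing $0$. This gives the required cylinder.
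\end{proof}

\subsection{Independent directions}
Let $x\in\pi^{-1}(B^\circ)$ be a smooth point of $\cE$, with local equation $z$. The kernel of $\cT_x\to T_x\cY$ is a line, with generator $r(x)=z\partial_z$.

\begin{lemma}\label{lem:ends}
Let $\cE^*$ be the set of points $g(0)$, where $g$ is a log trivial cylinder with a simple pole at $0$. The following hold:
\begin{enumerate}
\item $\cE^*$ is Zariski open in $\cE$, and dense in each accessible component.
\item Near each $x\in\cE^*$ there is a holomorphic section $v$ of $\cT$ with $v(x)=r(x)$ and the following property. For every nearby $x'\in\cU$ there is a log trivial cylinder $g$ with $g(1)=x'$ and $g'(1)=v(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=g_0(0)$. Apply Definition-Lemma~\ref{def:moduli} with $T=B^\circ$, $\cC=\bP^1\times B^\circ$, $q_0=1$, and the contact data of $g_0$. Then $M^{\tr}$ is smooth over $B^\circ$, and its relative tangent space $H^0(g_0^*\cT)$ maps onto the tangent space of $\cE\cap\cY_{\pi(x)}$ at $x$. So evaluation at $0$ is a smooth map $M^{\tr}\to\cE$ at $g_0$. With Proposition~\ref{prop:cylinder} this gives (1).

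Since $g_0$ is transverse to $\cE$, the universal map $M^{\tr}\times\bP^1\to\cY$ is a submersion at $(g_0,0)$. Let $w$ be the coordinate on $\bP^1$. The image of $w\partial_w$ is a regular section of the pullback of $\cT$, and its value at $(g_0,0)$ is $r(x)$. Pull it back along a local holomorphic section of the submersion to define $v$. If $x'=g(w_0)\in\cU$, then $w_0\ne0$, and the cylinder $w\mapsto g(w_0w)$ has the property in (2).
\end{proof}

\begin{assumption}\label{ass:section}
There is a very free section $\sigma$ with $e(\sigma)\le0$, such that every $\cE_l$ with $\cE_l\cdot\sigma>0$ is accessible. We put $d=\cE\cdot\sigma$.
\end{assumption}

By Proposition~\ref{prop:trivial} and Lemma~\ref{lem:ends}, we may replace $\sigma$ by a general deformation and assume the following: $\sigma$ is log trivial, it has simple poles $p_1,\dots,p_d\in B^\circ\setminus\{c\}$, and each $\sigma(p_a)$ lies in $\cE^*$. We identify every fibre of $\sigma^*\cT$ with $W=H^0(\sigma^*\cT)$.

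\begin{proposition}\label{prop:span}
There are distinct points $b_1,\dots,b_n\in B^\circ\setminus\{c,p_1,\dots,p_d\}$ and log trivial cylinders $g_i$ with $g_i(1)=\sigma(b_i)$, such that $g_1'(1),\dots,g_n'(1)$ is a basis of $W$.
\end{proposition}

\begin{proof}
Put $r_a=r(\sigma(p_a))\in W$. The normal bundle of $\sigma$ is the sheaf of rational sections of $\sigma^*\cT=W\otimes\cO_B$ that are regular away from the $p_a$ and have at most a simple pole at $p_a$, with residue in $\bC r_a$. A non-zero linear form on $W$ killing all the $r_a$ would therefore give a non-zero map from the normal bundle to $\cO_B$. This is impossible, since the normal bundle is ample. So the $r_a$ span $W$.

Renumber so that $r_1,\dots,r_n$ is a basis. Choose $b_i\ne p_i$ close to $p_i$, and take $g_i$ from Lemma~\ref{lem:ends}(2). Then $g_i'(1)$ tends to $r_i$ as $b_i\to p_i$. The result follows.
\end{proof}

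\section{Gluing and density}\label{sec:gluing}

We keep Assumption~\ref{ass:section} and the data of Proposition~\ref{prop:span}, and put $N=d+2n$.

\begin{construction}\label{con:comb}
We now let the points $p_a$ and $b_i$ vary. Give $\bA^N$ the coordinates
\[
(p,b,\delta)=(p_1,\dots,p_d,\ b_1,\dots,b_n,\ \delta_1,\dots,\delta_n),
\]
and let $\tau_0$ be the point with the chosen values of $p,b$ and with $\delta=0$. Let $T$ be the Zariski open neighborhood of $\tau_0$ on which the sets $\{p_a\}$ and $\{b_i,b_i+\delta_i\}$ are pairwise disjoint and contained in $B^\circ$.

Let $\cC$ be the blowup of $B\times T$ along the $n$ disjoint centers $\{t=b_i,\ \delta_i=0\}$. The function
\[
w_i=1-\frac{\delta_i}{t-b_i}
\]
is a morphism $\cC\to\bP^1$. When $\delta_i=0$ the fibre of $\cC$ has an extra component with coordinate $w_i$, whose point $w_i=1$ is attached to $b_i\in B$. We mark the sections $q_0=c$, $t=p_a$, $w_i=0$ and $w_i=\infty$.

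For $\mm=(m_1,\dots,m_n)\in\bZ^n_{>0}$, map $\cC_{\tau_0}$ to $\cY$ by $\sigma$ on $B$ and by $g_i(w_i^{m_i})$ on the $i$-th extra component. The pullback of $\cT$ is trivial on each component of this tree, and hence trivial. Take the moduli space of Definition-Lemma~\ref{def:moduli} with the contact data of this map, and let $M_\mm$ be the connected component of $M^{\tr}$ containing it. Then $M_\mm$ is irreducible, and it is \'etale over
\[
\Lambda=T\times\cU_c ,
\]
which does not depend on $\mm$. Let $M'_\mm\subset M_\mm$ be the dense open subset where every $\delta_i$ is non-zero. Its points are log trivial sections of $\pi$ with poles in $S=\{p_a,\ b_i,\ b_i+\delta_i\}$.
\end{construction}

Write points of $\Lambda$ as $(\nu,\delta)$ with $\nu=(p,b,u)$, and let $(\nu_0,0)$ be the point $(\tau_0,\sigma(c))$. Near this point, $M_\mm\to\Lambda$ has a unique holomorphic section $f_\mm(\nu,\delta)$ through the map just constructed. Its domain may depend on $\mm$.

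For $\nu$ near $\nu_0$, Definition-Lemma~\ref{def:moduli} also gives a unique small deformation $\sigma_\nu$ of $\sigma$ with poles $p$ and $\sigma_\nu(c)=u$. Likewise it gives unique small deformations $g_{i,\nu}$ of $g_i$ with $g_{i,\nu}(1)=\sigma_\nu(b_i)$. Let $v_{i,\nu}$ be the global section of $\sigma_\nu^*\cT$ whose value at $b_i$ is $g_{i,\nu}'(1)$. These objects are holomorphic in $\nu$ and independent of $\mm$. By Proposition~\ref{prop:span}, the $v_{i,\nu}$ form a frame.

\begin{lemma}\label{lem:first}
For $\nu$ near $\nu_0$ and $t\notin\{b_1,\dots,b_n\}$,
\[
f_\mm(\nu,0)(t)=\sigma_\nu(t),\qquad
\frac{\partial f_\mm}{\partial\delta_i}(\nu,0)(t)=-\frac{m_i}{t-b_i}\,v_{i,\nu}(t).
\]
\end{lemma}

\begin{proof}
The maps $\sigma_\nu$ and $g_{i,\nu}(w_i^{m_i})$ glue to a local section of $M_\mm\to\Lambda$ over $\{\delta=0\}$. By uniqueness it is $f_\mm(\nu,0)$. This gives the first formula.

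Let $\theta$ be the derivative in the second formula. The poles $p_a$ and the value at $c$ do not depend on $\delta_i$. So $\theta$ is a holomorphic section of $\sigma_\nu^*\cT$ on $B\setminus\{b_1,\dots,b_n\}$, and it vanishes at $c=\infty$. For $j\ne i$, the family $\cC$ is a product in the direction of $\delta_i$ near the $j$-th node. So $\theta$ is holomorphic at $b_j$.

Near the $i$-th node, use the coordinates $\xi=t-b_i$ and $\eta=1-w_i$ in place of $t$ and $\delta_i$, so that $\xi\eta=\delta_i$. In relative coordinates on $\cU$, the map $f_\mm$ is given by a holomorphic function $\phi(\xi,\eta)$, where we suppress the other parameters. Then
\[
\theta=\xi^{-1}\,\partial_\eta\phi(\xi,0).
\]
On $\xi=0$ the map is $g_{i,\nu}((1-\eta)^{m_i})$. So $\theta$ has a simple pole at $b_i$ with residue $-m_i\,g_{i,\nu}'(1)$. A section of a trivial bundle on $\bP^1$ is determined by its principal parts and its value at $\infty$. This gives the second formula.
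\end{proof}

\begin{proposition}\label{prop:total}
The images of the maps
\[
M'_\mm\times B\to\Lambda\times\cY,\qquad(f,t)\mapsto(\Phi(f),f(t)),
\]
for $\mm\in\bZ_{>0}^n$, have Zariski dense union.
\end{proposition}

\begin{proof}
Fix $t_0\in B^\circ$ different from $c$, the $p_a$ and the $b_i$. If the union is not dense, it is annihilated by a non-zero regular function $P$ on a Zariski neighborhood of $((\nu_0,0),\sigma(t_0))$.

Choose holomorphic coordinates $(\nu,t,\delta,z)$ near this point, with $z\in\bC^n$, such that $z=0$ is the locus of the points $((\nu,\delta),\sigma_\nu(t))$. Lemma~\ref{lem:first} says that along $f_\mm$,
\[
z=\sum_{i=1}^n m_i\,\delta_i\,a_i(\nu,t)+O(|\delta|^2).
\]
Here the $a_i$ are independent of $\mm$, are holomorphic on a fixed connected neighborhood $O$ of $(\nu_0,t_0)$, and form a basis of $\bC^n$ at every point of $O$.

Shrink $O$ and expand $P$ as a power series in $(\delta,z)$ with coefficients holomorphic on $O$. Let $P_0$ be its non-zero homogeneous part of lowest degree. By continuity $P$ vanishes along $f_\mm$ for all small $\delta$. Taking the lowest order term in $\delta$ gives
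\[
P_0\Bigl(\nu,t;\ \delta,\ \sum_i m_i\delta_ia_i(\nu,t)\Bigr)=0 .
\]
At first this holds for $(\nu,t)$ in a neighborhood depending on $\mm$. By the identity theorem it holds on all of $O$.

Now fix $(\nu,t)\in O$ and $\delta\in(\bC^*)^n$. As $\mm$ varies, the vectors $\sum m_i\delta_ia_i(\nu,t)$ are Zariski dense in $\bC^n$. Hence $P_0=0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:density}
Notation as in \ref{not:family}. Suppose Assumption~\ref{ass:section} holds, and let $\cZ\subset\cY$ be closed of codimension at least two. For very general $(S,u)\in B^N\times\cU_c$ there are countably many sections $f$ with
\[
f(c)=u,\qquad f^{-1}(\cE\cup\cZ)\subset S,
\]
whose union is Zariski dense in $\cY$.
\end{theorem}

\begin{proof}
The parameters $(S,u)$ and $\lambda\in\Lambda$ differ by a linear change of coordinates. Choose a countable algebraically closed subfield $k_0\subset\bC$ over which $\cY$, $\cE$, $\cZ$, $\Lambda$ and all the $M'_\mm$, with their universal maps, are defined. A very general $\lambda$ lies over the generic point of $\Lambda$ as a $k_0$-variety. We take the sections in the fibres $(M'_\mm)_\lambda$. Each of these fibres is finite.

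Each $M'_\mm\times B$ is irreducible and dominates $\Lambda$, so its generic fibre over $\Lambda$ is dense in it. By Proposition~\ref{prop:total}, the images of these generic fibres have dense union in $\cY\times_{k_0} k_0(\Lambda)$. This remains true after the field extension $k_0(\Lambda)\subset\bC$ given by $\lambda$. Indeed, on an affine open subset it says that a family of ideals has zero intersection, and that is preserved by field extension. So our sections have dense union.

The sections in $M'_\mm$ are log trivial, so the evaluation map $M'_\mm\times B\to\cY$ is smooth away from the poles. The preimage of $\cZ\setminus\cE$ therefore has dimension less than $\dim\Lambda$. It does not meet the fibre over $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
Take $(\cY,\cE)=(Y,E)\times B$ and $\cZ=\overline Z\times B$, and let $\sigma$ be the graph of a parametrization of $C$. It is very free, with $e(\sigma)=(K_Y+E)\cdot C\le0$. The curve $C$ itself shows that every component of $\cE$ with positive degree on $\sigma$ is accessible. Apply Theorem~\ref{thm:density}. A very general $u$ lies in any prescribed dense open subset, so $U\setminus Z$ and $U$ are geometrically special.
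\end{proof}

\begin{remark}\label{rem:sharp}
The condition $e(\sigma)\le0$ cannot be dropped from Theorem~\ref{thm:density}. Suppose that for some $N$ a very general $(S,u)$ admits even one section through $u$ with poles in $S$. By countability, one of the spaces $M$ of Definition-Lemma~\ref{def:moduli} dominates $B^N\times\cU_c$. By generic smoothness, it contains a section $f$ for which $H^0(f^*\cT)$ generates the fibre at $c$. Then $f^*\cT$ is nef, so $e(f)\le0$. If $\cE\subset\bP^n\times B$ is a general divisor of bidegree $(n+1,j)$ with $j>0$ and $n\ge2$, every section has $e=j$. So for non-constant pairs the construction needs some further hypothesis.
\end{remark}

\section{Maximal boundary}\label{sec:maximal}

Here we prove Theorem~\ref{thm:integral}. We use the following standard form of the smoothing of combs; see \cite{KMM}, \cite[IV.6.10 and its proof]{Ko} and \cite[\S2]{GHS}.

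\begin{lemma}\label{lem:comb}
Let $\cX\to B$ be a morphism from a smooth projective variety, with rationally connected general fibre. Let $\sigma_0$ be a section and $S_0\subset B$ a finite set. Then there is a very free section that is numerically equivalent to the sum of $\sigma_0$ and some curves in fibres over $B\setminus S_0$.
\end{lemma}

\begin{proposition}\label{prop:height}
Let $(X,D)$ be as in Theorem~\ref{thm:integral}. There are a smooth projective model $\cX\to B$ of $X$ and a very free section $\sigma$ with $\deg\sigma^*(K_{\cX/B}+\cD)=0$, where $\cD$ is the closure of $D$.
\end{proposition}

\begin{proof}
Scale $\Omega$ by an element of $F^*$ so that $h(q)=1$ in \eqref{eq:split}. We view $\Omega$ as a rational section of the relative canonical bundle of any smooth birational model over $B$. Its order along a vertical prime divisor depends only on the corresponding valuation. Start with any smooth projective model $\cX_0$ of $X$. Choose a non-empty finite set $S_0\subset B$ such that $\Omega$ has order zero along every vertical divisor of $\cX_0$ over $B\setminus S_0$.

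By resolution of singularities, there is a smooth projective $\cY'\to B$ with two properties. First, its generic fibre agrees near $q$ with the model in \eqref{eq:split}. Second, the horizontal zeros and poles of $\Omega$, together with the fibres over $S_0$, have snc support. The point $q$ defines a section $\sigma_0$ of $\cY'$.

For $b\in S_0$ let $\Gamma_b$ be the component of $\cY'_b$ through $\sigma_0(b)$. It has multiplicity one, because it meets a section. The closures of the $n$ divisors $\{z_i=0\}$ also pass through $\sigma_0(b)$, so no other component of our snc divisor does. Let $z'_i$ be local equations for these closures, and let $\tau$ be a local parameter of $B$ at $b$. Then $\tau,z'_1,\dots,z'_n$ are coordinates at $\sigma_0(b)$, and
\[
\Omega=\tau^{j}h'\,\frac{dz'_1}{z'_1}\wedge\dots\wedge\frac{dz'_n}{z'_n},\qquad j=\ord_{\Gamma_b}\Omega,
\]
with $h'$ a unit. Comparing iterated residues at $q$ gives $\tau^j\,\sigma_0^*h'=h(q)=1$. So $\ord_{\Gamma_b}\Omega=0$.

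Blow up $\cX_0$ over $S_0$ to get a smooth projective model $\cX$ of $X$ on which each $\Gamma_b$ appears as a divisor \cite[Lemma 2.45]{KM}. The map $\cY'\dashrightarrow\cX$ is a local isomorphism at the general point of each $\Gamma_b$. Apply Lemma~\ref{lem:comb} to $\sigma_0$ on $\cY'$. A general deformation of the resulting section meets each $\Gamma_b$ at a general point. So it gives a section $\sigma_1$ of $\cX$ meeting each $\Gamma_b$.

On $\cX$ we have
\[
K_{\cX/B}+\cD\sim\sum_\Gamma\ord_\Gamma(\Omega)\,\Gamma ,
\]
where $\Gamma$ runs over the components of the fibres over $S_0$. A section meets only one component of each fibre. Hence this divisor has degree zero on $\sigma_1$. It also has degree zero on every curve in a fibre over $B\setminus S_0$. Now apply Lemma~\ref{lem:comb} to $\sigma_1$ on $\cX$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Take $\cX$ and $\sigma$ from Proposition~\ref{prop:height}. Let $\cY\to\cX$ be a log resolution of $(\cX,\cD)$ that is an isomorphism away from $\Sing\cD$. Let $\cE$ be the closure of the complement of $U$ in the generic fibre of $\cY$. As $(X,D)$ is log canonical, we are in the situation of Notation~\ref{not:family}.

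A general deformation of $\sigma$ misses $\Sing\cD$. So it lifts to a very free section of $\cY$ with $e=0$, and the only components of $\cE$ that it meets are strict transforms of components $\cD_l$ of $\cD$.

These components are accessible. Indeed, a general fibre $\cX_b$ is smooth and rationally connected. By \cite[IV.3.9]{Ko} it contains a very free curve through a point of $\cD_l$ and a point outside $\cD$. A general deformation of this curve misses $\Sing\cD$. Its lift to $\cY_b$ has degree zero for $K_{\cY_b}+\cE_b$ and positive degree for the strict transform of $\cD_l$.

So Assumption~\ref{ass:section} holds. Apply Theorem~\ref{thm:density} with $\cZ$ the closure of $Z$. We obtain a finite set $S$ and sections of $\cY\setminus(\cE\cup\cZ)$ over $B\setminus S$ with dense union. Their generic points are Zariski dense in $U$. The models $\cV$ and $\cY\setminus(\cE\cup\cZ)$ of $U\setminus Z$ are isomorphic over the complement of finitely many points of $B$. Adding these points to $S$ completes the proof.
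\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} F.~Bartsch, \emph{New examples of geometrically special varieties: K3 surfaces, Enriques surfaces, and algebraic groups}, preprint, 2025.

\bibitem{BJL} F.~Bartsch, A.~Javanpeykar and A.~Levin, \emph{Symmetric products and puncturing Campana-special varieties}, preprint, 2024.

\bibitem{Ca04} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem{Ca11} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu \textbf{10} (2011), 809--934.

\bibitem{CZ} Q.~Chen and Y.~Zhu, \emph{$\bA^1$-curves on log smooth varieties}, J. Reine Angew. Math. \textbf{756} (2019), 1--35.

\bibitem{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

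\bibitem{HT01} B.~Hassett and Y.~Tschinkel, \emph{Density of integral points on algebraic varieties}, in Rational points on algebraic varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001, 169--197.

\bibitem{HT08} B.~Hassett and Y.~Tschinkel, \emph{Log Fano varieties over function fields of curves}, Invent. Math. \textbf{173} (2008), 7--21.

\bibitem{JR} A.~Javanpeykar and E.~Rousseau, \emph{Albanese maps and fundamental groups of varieties with many rational points over function fields}, Int. Math. Res. Not. (2022).

\bibitem{KMc} S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999), no.~669.

\bibitem{KWY} S.~Keel, L.~White and T.~Y.~Yu, \emph{Log Calabi-Yau mirror symmetry and non-archimedean disks}, arXiv:2411.04067.

\bibitem{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi-Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023), 419--536.

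\bibitem{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\end{thebibliography}

\end{document}
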